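# The sharp exponent in the group-action Szemerédi–Trotter theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jing and Zou proved a power saving $|X|^{-\delta}$ for incidences between a finite subset $S$ of a linear group and a finite set $X$, when $|X|<|S|^r$ and cosets of nilpotent subgroups contain fewer than $|S|^{1-\varepsilon}$ elements of $S$. Their $\delta$ is exponentially small in $r/\varepsilon$. We show that in characteristic zero the true order is $(\varepsilon/r)^{3+o(1)}$. If $S$ is not concentrated on cosets of virtually soluble subgroups, we remove the restriction on $|X|$ altogether, in every characteristic. This comes from a solution, with polynomial bounds, of the one percent problem of Becker and Breuillard.

## 1. Introduction

Let $n\ge2$, let $F$ be a field, and let $S$ be a finite subset of $\mathrm{GL}_n(F)$ or $\mathrm{PGL}_n(F)$. Let $G=\langle S\rangle$ act on a set, and let $X$ be a finite subset of it. Put
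$$I(S,X)=|\{(g,x)\in S\times X: gx\in X\}|.$$
Let $\phi_k(X)$ be the proportion of $k$-tuples in $X^k$ with nontrivial stabiliser in $G$.

### Previous results

In characteristic zero, the main theorem of Jing and Zou [JZ, Theorem 1.3] assumes:

- **(H1)** $|X|<|S|^r$;
- **(H2)** $|S\cap gH|<|S|^{1-\varepsilon_2}$ for every coset of a nilpotent subgroup $H\le G$ of step at most $n-1$;
- **(H3)** $\phi_k(X)\ll|X|^{-\varepsilon_3}$.

It concludes that $I(S,X)<|S||X|^{1-\delta}$ for large $|X|$. With $\rho=\varepsilon_2/r$, the proof gives
$$\delta=\min\{\varepsilon_3/k,\ 2^{-O_n(k/\rho)}\}.$$
This extends a theorem of Bourgain [Bo] and makes effective a result of Bays, Dobrowolski and Zou [BDZ]. See also Murphy [Mu] for the affine group. I know of no better general bound. Estimates of classical Szemerédi–Trotter shape, including Lewko's in arbitrary fields [Le], are trivial when $|X|\ge|S|$.

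Let $\lambda$ be the left regular representation. Becker and Breuillard [BB] proved uniform bounds of the form $\|\lambda(\mu)\|\le1-c$ for measures on linear groups. They posed the *one percent problem*: does $\|\lambda(\mu)\|\ge\epsilon$ force mass at least $\delta_n(\epsilon)>0$ on a coset of an amenable subgroup? Breuillard and Jacobé de Naurois [BJ] proved this for free groups.

### New results

**Theorem 1.** *In characteristic zero, (H1)–(H3) imply $I(S,X)<|S||X|^{1-\delta}$ for large $|X|$ whenever*
$$\delta<\min\Big\{\frac{\varepsilon_3}{k},\ \frac{c_n(\rho/k)^3}{\log^5(2k/\rho)}\Big\}.$$

The exponent 3 is optimal.

**Theorem 2.** *Let $r\ge2$ and $\varepsilon_2\le1/3$, with $\rho$ sufficiently small. There are arbitrarily large $S,X\subset\mathrm{GL}_2(\mathbb C)$ satisfying (H1) and (H2) such that, for the free action by left multiplication, $I(S,X)\ge|S||X|^{1-C\rho^3}$. Here $C$ is absolute.*

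**Theorem 3.** *Over any field, suppose $|S\cap gH|\le|S|/K$ for every coset of a virtually soluble subgroup. Then for every finite $X$ and every $k$,*
$$I(S,X)\le\big(C_nK^{-c_n}+\phi_k(X)\big)^{1/k}|S||X|.$$
*In characteristic zero it suffices to consider subgroups triangularisable over $\overline F$.*

So under this hypothesis (H1) is not needed for a saving that is a power of $K$. When (H1) does hold and $K=|S|^{\varepsilon_2}$, the dependence of $\delta$ on $\rho$ is linear.

For a probability measure $\mu$ on a group, define
$$\Lambda(\mu,M)=\sup\{\|\mu*f\|_2:\ f\ge0,\ \|f\|_2=1,\ |\operatorname{supp}f|\le M\},$$
so that $\Lambda(\mu,\infty)=\|\lambda(\mu)\|$. Theorems 1 and 3 follow from the next result.

**Theorem 4.** *Let $\mu$ be a finitely supported probability measure on $\mathrm{GL}_n(F)$ or $\mathrm{PGL}_n(F)$.*

*(a) If $\mu(gH)\le1/K$ for all cosets of virtually soluble subgroups (in characteristic zero, of subgroups triangularisable over $\overline F$), then $\|\lambda(\mu)\|\le C_nK^{-c_n}$.*

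*(b) If $\operatorname{char}F=0$ and $\mu(gH)\le1/K$ for all cosets of nilpotent subgroups of step at most $n-1$, then for $r\ge1$,*
$$\Lambda(\mu,K^r)\le C_nK^{-c_n/\omega(r)},\qquad \omega(r)=r^2\log^5(2r).$$

Part (a) extends to countable supports by truncation, so it solves the one percent problem.

No improvement is claimed over finite fields, where the hypothesis of Theorem 3 forces $K\le1$.

The proofs use heights in place of the Balog–Szemerédi–Gowers and product theorems. Section 3 relies on Breuillard's height gap theorem [Br], and Lemma 3.3 is related to the ping-pong with overlaps of [BB]. Theorem 2 uses the number fields employed in [BSSZ].

## 2. Preliminaries

Measures are finitely supported, $\check\mu(g)=\mu(g^{-1})$, and $(gf)(x)=f(g^{-1}x)$. Constants $c,C>0$ depend only on the matrix size. A bound $\mu(gA)\le\epsilon$, valid for all $g$, is inherited by $\nu*\mu$ for any probability measure $\nu$.

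**Lemma 2.1.**

*(a) $\Lambda(\mu,M)$ is independent of the ambient group and invariant under left translation of $\mu$. It does not decrease when $\mu$ is pushed forward by a homomorphism.*

*(b) If $\Lambda(\mu,M)>\alpha$, there is a set of $\mu$-mass at least $\alpha/2$ on which every probability measure $\mu'$ has $\Lambda(\mu',M)\ge\alpha/2$.*

*(c) Let $\nu$ be symmetric of mass at most 1. Let $\Phi$ be a real function on a subset $X$ of the group, with $\nu\{g: gx\in X,\ \Phi(gx)\le\Phi(x)\}\le\theta$ for all $x\in X$. Then $|\langle\nu*f,f\rangle|\le2\sqrt\theta\|f\|_2^2$ for $f$ supported in $X$.*

*(d) For such $\nu$, suppose $f$ is finitely supported and $\langle\nu*f,f\rangle>2\sqrt\theta\|f\|_2^2$. Then some nonempty $X\subset\operatorname{supp}f$ has $\nu\{g:gx\in X\}>\theta$ for all $x\in X$.*

*Proof.* For (a), decompose $f$ over cosets. For a homomorphism, replace $f$ by its $\ell^2$-norms on the fibres.

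For (b), take unit vectors $f,f'\ge0$ with $|\operatorname{supp}f|\le M$ and $\langle\mu*f,f'\rangle>\alpha$. Use the set $\{g:\langle gf,f'\rangle\ge\alpha/2\}$.

For (c), symmetry bounds the form by twice the sum of $\nu(g)|f(x)f(gx)|$ over pairs with $\Phi(gx)\le\Phi(x)$. Apply Cauchy–Schwarz.

If (d) fails, all points of $\operatorname{supp}f$ can be deleted one at a time, each having degree at most $\theta$ when deleted. Apply (c) with $\Phi$ equal to minus the deletion time. ∎

**Heights** (see [BG, Chapter 1]). Let $L$ be a number field, or an infinite finitely generated field of characteristic $p$. It has places $v$ with weights $n_v>0$ such that $\sum n_v\log|x|_v=0$ for $x\ne0$. The archimedean places have total weight $\iota$, where $\iota=1$ for number fields and $\iota=0$ otherwise. Put $h(x)=\sum n_v\log^+|x|_v$. Then
$$h(x)=\tfrac12\sum n_v\big|\log|x|_v\big|\quad(x\neq0),\qquad h(xy)\le h(x)+h(y),$$
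and $h(x_1+\dots+x_s)\le\sum h(x_i)+\log s$. In characteristic $p$, the elements of height zero form a finite field.

A finitely generated domain of characteristic zero has a homomorphism to a number field keeping any given finite set of nonzero elements nonzero. We call this *specialising*. It can be chosen to preserve all linear independences among finitely many matrices, and by Lemma 2.1(a) it does not decrease $\Lambda$.

**Selecting a factor of least radius.** Let $\operatorname{rad}$ be any nonnegative monotone function on finite subsets of a group. Call a probability measure *$(R,\epsilon)$-spread* if every set of radius less than $R$ has mass at most $\epsilon$.

**Lemma 2.2.** *Let $\mu_1,\dots,\mu_T$ be probability measures, and let $p,\tau\in(0,1]$ with $1/p\in\mathbb N$. Apart from a remainder of mass at most $T\tau$, the measure $\bigotimes\mu_j$ is a mixture of products $\bigotimes\mu_j'$ of probability measures of the following kind. For some $i$, we have $\mu_i'\le\mu_i/p$. For $j\ne i$, we have $\mu_j'\le\mu_j/\tau$ and $\mu'_j$ is $(R,p/\tau)$-spread, where $R=\operatorname{rad}(\operatorname{supp}\mu_i')$.*

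*Proof.* Split each $\mu_j$ into $1/p$ pieces of mass $p$. At stage $l$, take the piece from a set of least radius $R_{j,l}$ among those with remaining mass at least $p$. Then $R_{j,l}$ is nondecreasing in $l$. The pieces numbered $l$ or more give total mass less than $p$ to any set of radius less than $R_{j,l}$.

Choose piece numbers $l_j$ independently and uniformly. Let $i$ be the first index minimising $R_{j,l_j}$, and condition on $(i,l_i)$. The other $l_j$ remain independent. Each is uniform on a final segment on which $R_{j,l}\ge R_{i,l_i}$.

Discard $(i,l_i)$ if one of these segments has fewer than $\tau/p$ elements. In that event some $l_j$ is among the last $\tau/p$ values, which has probability at most $T\tau$. The remaining conditional laws are as required. ∎

## 3. The irreducible case

All subalgebras are unital.

**Proposition 3.1.** *Let $F$ be algebraically closed, $N\ge2$, and $\mu$ a probability measure on $\mathrm{SL}_N(F)$. Suppose $\mu(g\mathcal A)\le\epsilon$ for all invertible $g$ and all proper subalgebras $\mathcal A\subset M_N(F)$. In characteristic $p$, suppose also that cosets of finite subgroups have mass at most $\epsilon$. Then $\|\lambda(\mu)\|\le C\epsilon^c$.*

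We first work over a field $L$ as above. Let $\Omega_v$ be an algebraic closure of $L_v$. Give $\Omega_v^N$ the Euclidean norm if $v$ is archimedean and the sup norm otherwise. Write $\|\cdot\|$ for the operator norm. Let $\mathcal K_v\le\mathrm{SL}_N(\Omega_v)$ be the group of isometries, and let $\mathcal B_v=\mathrm{SL}_N(\Omega_v)/\mathcal K_v$, with base point $o$.

For $g\in\mathcal K_v\operatorname{diag}(t_i)\mathcal K_v$ put $\ell_v(g)=(\sum\log^2|t_i|_v)^{1/2}$. Then
$$0\le\log\|g\|\le\ell_v(g)=\ell_v(g^{-1})\le N^2\log\|g\|.$$
The distance $d_v(go,g'o)=\ell_v(g^{-1}g')$ is that of the symmetric space, or of the Bruhat–Tits building over a finite extension of $L_v$. These spaces are CAT(0) [BH, II.10]. Midpoints exist in $\mathcal B_v$ because the $t_i$ have square roots. The midpoint $m$ of $z,z'$ satisfies
$$d_v(m,y)\le\frac{d_v(z,y)+d_v(z',y)}2,\qquad d_v(m,y)^2\le\frac{d_v(z,y)^2+d_v(z',y)^2}2-\frac{d_v(z,z')^2}4.\tag{1}$$

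Let $\mathcal B$ be the set of $x\in\prod\mathcal B_v$ with $x_v=o$ for almost all $v$, with metric $D=\sum n_vd_v$. For finite $A\subset\mathrm{SL}_N(L)$ define
$$\operatorname{rad}A=\inf_{x,y\in\mathcal B}\max_{g\in A}D(gx,y).$$
Note that $\operatorname{rad}A^{-1}=\operatorname{rad}A$.

**Lemma 3.2.** *If $g_1,\dots,g_q$ are independent with $(R,\tau)$-spread laws, then for all $x,y\in\mathcal B$,*
$$\mathbb P\big(D(g_1\cdots g_qx,y)<\sqrt qR/8\big)\le(q\tau)^{2^{-q}}.$$

*Proof.* Suppose not, and take two independent copies $g_i^0,g_i^1$ of each $g_i$. By $q$ applications of Cauchy–Schwarz, with probability greater than $q\tau$ all $2^q$ products $g_1^{e_1}\cdots g_q^{e_q}$ send $x$ to distance less than $\sqrt qR/8$ from $y$.

Set $m_{q+1}=x$, and let $m_i$ be the coordinatewise midpoint of $g_i^0m_{i+1}$ and $g_i^1m_{i+1}$. The point $m_{i+1}$ is independent of $g_i^0,g_i^1$. So with probability at least $1-q\tau$ we have $D(g_i^0m_{i+1},g_i^1m_{i+1})\ge R$ for all $i$. Fix an outcome with both properties.

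Now choose $e\in\{0,1\}^q$ uniformly and fix $v$. Put
$$Y_i=d_v(g_1^{e_1}\cdots g_i^{e_i}m_{i+1},y),\quad \delta_{i,v}=\tfrac12d_v(g_i^0m_{i+1},g_i^1m_{i+1}),\quad s^2=\sum_i\delta_{i,v}^2.$$
By (1), both $Y_i$ and $Y_i^2-\sum_{j\le i}\delta_{j,v}^2$ are submartingales. Also $|Y_i-Y_{i-1}|\le s$.

We claim $\mathbb EY_q\ge s/4$. This is clear if $Y_0\ge s$. Otherwise stop when first $Y_i\ge s$, or at time $q$, and call the stopped value $Y_*\le2s$. If $P$ is the probability of stopping at time $q$, then $\mathbb EY_*^2\ge s^2P$ and $\mathbb EY_*^2\ge s^2(1-P)$. Hence $\mathbb EY_q\ge\mathbb EY_*\ge\mathbb EY_*^2/(2s)\ge s/4$.

Summing over $v$ gives
$$\mathbb E\,D(g_1^{e_1}\cdots g_q^{e_q}x,y)\ge\frac1{4\sqrt q}\sum_{i,v}n_v\delta_{i,v}\ge\sqrt qR/8,$$
a contradiction. ∎

**Lemma 3.3.** *There is $C_1=C_1(N)$ with the following property. Let the probability measure $\sigma$ give mass at most $\tau$ to every proper linear subspace of $M_N$, and suppose $D(gx,y)\le R$ on its support. Let $\eta$ be symmetric, of mass at most 1, and supported on $\{u:D(uy,y)>C_1(R+\iota)\}$. Then $\|\lambda(\check\sigma*\eta*\sigma)\|\le C\sqrt\tau$.*

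*Proof.* Write $x_v=a_vo$ and $y_v=b_vo$. For $g\in\operatorname{supp}\sigma$, $u\in\operatorname{supp}\eta$ and $z\in\mathrm{SL}_N(L)$, put
$$g_v=b_v^{-1}ga_v,\quad u_v=b_v^{-1}ub_v,\quad z_v=a_v^{-1}z,\quad\Phi(z)=\sum_vn_v\log\|z_v\|.$$
Fix $u,z$. Call $g$ *bad* if $\Phi(g'^{-1}ugz)\le\Phi(z)$ for some $g'\in\operatorname{supp}\sigma$. Since $\sum n_v\ell_v(g'_v)\le R$, a bad $g$ satisfies
$$\sum_vn_v\log\frac{\|u_vg_vz_v\|}{\|z_v\|}\le R.\tag{2}$$

Let $M=N^2$ and $s=M^2+M$. Suppose $g_1,\dots,g_s$ are bad and any $M$ of them are linearly independent. For each set $I$ of $M$ indices, let $\Delta_I\in L^*$ be the determinant of the vectors $(g_i)_{i\in I}$. The vectors $(g_{i,v})_{i\in I}$ have the same determinant. Put
$$e_{I,v}=\sum_{i\in I}\ell_v(g_{i,v})-\log|\Delta_I|_v+C1_{v\mid\infty},\qquad e_v=\sum_Ie_{I,v}+\sum_i\ell_v(g_{i,v}).$$
For suitable $C$ each $e_{I,v}$ is nonnegative. The product formula gives $\sum n_ve_v\ll R+\iota$.

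Some matrix unit $E$ has $\|u_vEz_v\|\ge\|u_v\|\|z_v\|$, up to a constant factor at archimedean places. Expand $E$ in the basis $(g_{i,v})_{i\in I}$ by Cramer's rule. This gives
$$\max_{i\in I}\log\frac{\|u_vg_{i,v}z_v\|}{\|z_v\|}\ge\log\|u_v\|-e_{I,v}\ge\frac{\ell_v(u_v)}M-e_v.$$
Thus at each place all but at most $M-1$ indices satisfy the last bound. Every index satisfies the lower bound $-\ell_v(u_v)-e_v$. So the sum over all $s$ indices is at least $\ell_v(u_v)-se_v$. Summing over $v$ and using (2), we get $D(uy,y)\ll R+\iota$. This is false if $C_1$ is large.

A maximal family of bad elements in linear general position therefore has fewer than $s$ members. Hence the bad elements lie in at most $2^s$ proper subspaces and have mass at most $2^s\tau$. Apply Lemma 2.1(c). ∎

*Proof of Proposition 3.1.* We may assume $\epsilon$ is small. Replacing $\mu$ by $\check\mu*\mu$, we may assume it is symmetric.

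**Step 1: escape from subspaces** (in the spirit of [EMO]). For $j<N^2$ let $p_j=\sup_{\dim W\le j}\mu^{*j}(W)$, so $p_0=0$. If a proper subspace $W$ contains an invertible matrix, then $\{m:mW\subset W\}$ is a proper subalgebra. So $g^{-1}W=g'^{-1}W$ has probability at most $\epsilon$ for independent $g,g'\sim\mu$. Cauchy–Schwarz gives
$$\mu^{*j}(W)^2\le\mathbb E\,\mu^{*(j-1)}(g^{-1}W\cap g'^{-1}W)\le\epsilon+p_{j-1}.$$
Hence $p_j\le2\epsilon^{2^{-j}}$. Replace $\mu$ by $\mu^{*(N^2-1)}$ and adjust $\epsilon$. We may now assume that every proper subspace has mass at most $\epsilon$.

In characteristic zero, specialise to a number field $L$. In characteristic $p$, let $L$ be generated by the matrix entries. It is infinite by the hypothesis on finite subgroups. Put $1/\tau=\lfloor\epsilon^{-1/3}\rfloor$.

**Step 2: radii are not small.** Let $\sigma\le\mu/\tau^2$ be a probability measure with support $A$, and let $R=\operatorname{rad}A$. Proper subspaces have $\sigma$-mass at most $\tau$. We claim that $R>0$ and $\iota\le CR$.

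Let $\Gamma=\langle A^{-1}A\rangle$. For $\gamma\in(A^{-1}A)^m$ we have $\inf_xD(\gamma x,x)\le2mR$. Also $d_v(\gamma x_v,x_v)$ bounds the logarithm of the $v$-adic spectral radius of $\gamma$.

In characteristic $p$, if $R=0$ then all traces in $\Gamma$ have height zero, so there are finitely many of them. Since $\Gamma$ spans $M_N$, it is then finite. But $\sigma$ is supported on one coset of $\Gamma$, a contradiction.

In characteristic zero, a virtually soluble subgroup of $\mathrm{GL}_N$ has a triangularisable subgroup of index $O_N(1)$ (Mal'cev and Platonov [We, Chapters 3 and 10]). Each coset of that subgroup has $\sigma$-mass at most $\tau$, so $\Gamma$ is not virtually soluble. We now use [Br, Corollary 1.7]: if a finite set $E\ni1$ generates a subgroup of $\mathrm{GL}_N(\overline{\mathbb Q})$ that is not virtually soluble, then some element of $E^{O_N(1)}$ has an eigenvalue of height at least $c_N$. With $E=A^{-1}A$ this gives $R\ge c$.

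**Step 3.** Let $q=q(N)$ be large. Apply Lemma 2.2 to $T=2q+1$ copies of $\mu$, with $p=\tau^2$. Consider one resulting convolution $\mu_1'*\dots*\mu_T'$, with selected factor $\sigma$ of radius $R$. After taking the adjoint if necessary, it contains a block $\nu*\sigma$, where $\nu$ is a convolution of $q$ measures that are $(R,\tau)$-spread.

Choose $x,y$ with $D(gx,y)\le2R$ on $\operatorname{supp}\sigma$. By Step 2, we can fix $q$ so that $\sqrt qR/8>C_1(2R+\iota)$. By Lemma 3.2, all but $(q\tau)^{2^{-q}}$ of the mass of $\check\nu*\nu$ lies on the symmetric set where $D(uy,y)\ge\sqrt qR/8$. Lemma 3.3 gives
$$\|\lambda(\nu*\sigma)\|^2=\|\lambda(\check\sigma*\check\nu*\nu*\sigma)\|\le(q\tau)^{2^{-q}}+C\sqrt\tau.$$
Therefore $\|\lambda(\mu)\|^T=\|\lambda(\mu^{*T})\|\le T\tau+C\tau^c$. ∎

## 4. The affine group

Identify the map $x\mapsto ax+b$ with the point $(a,b)$, and call $a$ its *multiplier*. Left translates of lines in the $(a,b)$-plane are lines. Write $\mathsf t_b$ for translation by $b$.

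**Proposition 4.1.** *Let $\operatorname{char}F=0$. If a probability measure $\mu$ on $\mathrm{Aff}(F)$ gives mass at most $1/K$ to every line, then $\Lambda(\mu,K^r)\le2K^{-c/\omega(r)}$ for $r\ge1$.*

By specialising, we work over a number field $L$. We also write $[w,y]$ for the map $x\mapsto w(x+y)$. Left multiplication is then
$$(a,b)[w,y]=[aw,\ y+b/(aw)].\tag{3}$$

### 4.1. Three lemmas

The first lemma produces translations that almost preserve $f$.

**Lemma 4.2.** *Let lines have $\nu$-mass at most $\epsilon$, and let $f\ge0$ be a unit vector with $\|\nu*f\|_2\ge\theta$. If $a$ is the multiplier of a $\nu$-random element, then $\mathbb E\langle\mathsf t_{b_0a}f,f\rangle\ge\theta^8-2\epsilon$ for some $b_0\ne0$.*

*Proof.* For characters $\chi$ of the discrete group $(L,+)$, put $\hat f_w(\chi)=\sum_yf([w,y])\chi(y)$. Use (3) and Parseval on the fibre with multiplier $waa'$. For $g=(a,b)$ and $g'=(a',b')$ this gives
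$$\langle gf,g'f\rangle=\sum_w\int\chi\Big(\frac{b-b'}{waa'}\Big)\hat f_{wa'}(\chi)\overline{\hat f_{wa}(\chi)}\,d\chi.$$
The first factor is a Hermitian kernel $A_{w,\chi}(g,g')$ on $L^2(\nu)$. Thus
$$\theta^2\le\sum_w\int\|A_{w,\chi}\|\ \mathbb E|\hat f_{wa}(\chi)|^2\,d\chi.$$
For independent $(a_i,b_i)\sim\nu$, we have
$$\|A_{w,\chi}\|^4\le\operatorname{tr}A_{w,\chi}^4=\mathbb E\chi(\Theta/w),\qquad\Theta=\sum_{i\in\mathbb Z/4}\frac{b_i-b_{i+1}}{a_ia_{i+1}}.$$
The weights $\mathbb E|\hat f_{wa}|^2d\chi$ have total mass 1. Jensen's inequality gives
$$\theta^8\le\mathbb E\sum_w\int\chi(\Theta/w)|\hat f_{wa}(\chi)|^2d\chi=\mathbb E\langle\mathsf t_{a\Theta}f,f\rangle,$$
with $a$ independent of $\Theta$.

Finally $\Theta=\det(P_1-P_3,P_2-P_4)$, where $P_i=(b_i/a_i,1/a_i)$. This change of coordinates preserves lines, so $\mathbb P(\Theta=0)\le2\epsilon$. Take $b_0$ to be a suitable nonzero value of $\Theta$. ∎

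For finite $A\subset L^*$ put $\operatorname{rad}A=\min_{x\in L^*}\max_{a\in A}h(a/x)$. The minimum exists by Northcott's theorem. The radius of a set of affine maps is that of its multipliers. In this setting Lemma 3.2 holds without the loss in the exponent.

**Lemma 4.3.** *If $t\ge2$ and $a_1,\dots,a_t\in L^*$ are independent with the same $(R,\tau)$-spread law, $R>0$, then $\mathbb P(h(a_1\cdots a_t)\le\sqrt tR/4)\le2\sqrt\tau$.*

*Proof.* We first show that independent identically distributed vectors $\xi_i\in\mathbb R^d$ satisfy
$$\mathbb Ee^{-|\xi_1+\dots+\xi_t|^2/(2t)}\le\mathbb Ee^{-|\xi_1-\xi_2|^2/8}.\tag{4}$$
Let $p=t/(t-1)$, $\gamma(x)=e^{-|x|^2/2}$ and $f=\mathbb E\gamma(\cdot-\xi_1)$. The left side is $f^{*t}(0)/\gamma^{*t}(0)\le(\|\hat f\|_t/\|\hat\gamma\|_t)^t$. Gaussians are extremal in the Hausdorff–Young inequality [Be], so this is at most $(\|f\|_p/\|\gamma\|_p)^t$.

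Let $q$ be the random probability density proportional to $\gamma(\cdot-\xi_1)^p$. Two applications of Hölder's inequality give
$$\frac{\|f\|_p}{\|\gamma\|_p}=\|\mathbb Eq^{1/p}\|_p\le\|\mathbb Eq\|_1^{1-2/t}\|\mathbb Eq^{1/2}\|_2^{2/t}=\big(\mathbb Ee^{-p|\xi_1-\xi_2|^2/8}\big)^{1/t}.$$
This proves (4).

There is a positive random variable $V$ with $\mathbb Ee^{-Vx^2}=e^{-|x|}$. Take independent copies $V_v$. Apply (4) to the vectors $(s\sqrt{V_v/2}\,n_v\log|a_i|_v)_v$ and average over the $V_v$. We obtain
$$\mathbb Ee^{-sh(a_1\cdots a_t)/\sqrt t}\le\mathbb Ee^{-sh(a_1/a_2)/2}\le\tau+e^{-sR/2}.$$
Take $s=2\log(1/\tau)/R$ and use Markov's inequality. ∎

The third lemma says that numbers of small height have many distinct sums.

**Lemma 4.4.** *Let $R>0$ be sufficiently small and $Q\ge R^{-6}$. Suppose that for each $y\in Y\subset L$ there are at least $Q$ nonzero $b$ with $h(b)\le R$ and $y+b\in Y$. Then for each $y\in Y$ there are at least $Q^{c/(R\log(1/R))}$ elements $x$ with $h(x)\le2\log(1/R)$ and $y+x\in Y$.*

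*Proof.* Regard the archimedean places as a probability space, with a complex embedding fixed for each. Use the real inner product on its $L^2$ space. Put $u(b)=(b_v/|b|_v)_v$ and $l=\log(1/R)$. We claim that distinct nonzero $b_1,\dots,b_m$ of height at most $R$ satisfy
$$\Big\|\sum u(b_i)\Big\|_2\le4m\sqrt R+\sqrt{ml}.\tag{5}$$
This is the familiar discriminant argument for equidistribution of small points (compare [LM]).

At an archimedean place put $\zeta_i=u(b_i)e^{-|\log|b_i||-R}$. For unit complex numbers $u,u'$ we have $|e^pu-e^{p'}u'|^2=2e^{p+p'}(\cosh(p-p')-\operatorname{Re}u\bar u')$. Monotonicity of $\cosh$ on $[0,\infty)$ then gives
$$\log|b_i-b_j|\le\log^+|b_i|+\log^+|b_j|+R+\log|1-\zeta_i\bar\zeta_j|.$$
Moreover
$$\sum_{i,j}\log|1-\zeta_i\bar\zeta_j|=-\sum_{k\ge1}\frac1k\Big|\sum_i\zeta_i^k\Big|^2\le-\Big|\sum_i\zeta_i\Big|^2,$$
and each diagonal term is at least $-l$. Sum over $i\ne j$ and all places, using the ultrametric inequality at finite places. The product formula yields $\|\sum\zeta_i\|_2^2\le3m^2R+ml$. Since $\|u(b_i)-\zeta_i\|_2^2\le3R$, (5) follows.

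Let $\eta$ be a small absolute constant and $s=\lfloor\eta/R\rfloor$. We may take $Q$ to be an integer and fix $Q$ permitted steps at each point of $Y$. Perform an $s$-step random walk from $y$, with steps $b_i$. Put $x=\sum b_i$ and $U=\sum u(b_i)$. Then $h(x)\le sR+\log s\le2l$.

By (5), the conditional mean of $u(b_i)$ given the past has norm at most $5\sqrt R$. So $\|U-M\|_2\le5\sqrt{\eta s}$, where $M$ is a sum of $s$ martingale differences bounded by 2 at each place. We have $\mathbb E\|M\|_2^2\asymp s$ and $\mathbb E\|M\|_4^4\ll s^2$. Hölder's inequality gives $\mathbb E\|M\|_1\gg\sqrt s$.

By the Paley–Zygmund and Markov inequalities, there is $c_1>0$, independent of small $\eta$, such that with probability at least $c_1$,
$$\text{the }b_i\text{ are distinct},\qquad\|U\|_1\ge2c_1\sqrt s,\qquad\|U\|_2\le\sqrt s/c_1.$$
(Repeated steps have probability at most $s^2/Q$.) Call such walks *good*.

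Put $\xi=u(x)$, with $u(0)=0$. Outside a set of archimedean places of measure at most $2\eta$, we have $\sum_i|\log|b_i|_v|\le1$, and hence $|x_v-U_v|\le2$. So a good walk satisfies
$$\langle U,\xi\rangle\ge\|U\|_1-4-2\sqrt{2\eta}\|U\|_2\ge c_1\sqrt s,$$
provided that $\eta$, and then $R$, are small enough.

Let $\mathcal L(x)$ be the set of nonzero $b$ with $h(b)\le R$ and $\langle u(b),\xi\rangle\ge c_1/(2\sqrt s)$. We may assume $4\sqrt R\le c_1/(4\sqrt s)$. Then (5) gives $|\mathcal L(x)|\le16sl/c_1^2\le R^{-2}$.

The steps of a good walk that lie in $\mathcal L(x)$ contribute at least $c_1\sqrt s/2$ to $\langle U,\xi\rangle$. By (5) there are at least $m=\lceil c_1^2s/(16l)\rceil$ of them. For each fixed $x$, the probability of a good walk with sum $x$ is therefore at most
$$\binom sm(R^{-2}/Q)^m\le Q^{-m/2}.$$
So at least $c_1Q^{m/2}\ge Q^{m/4}$ sums occur. ∎

### 4.2. Proof of Proposition 4.1: setup

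By monotonicity we may assume $r$ is large. Put $\kappa=c_0/\omega(r)$ and $\alpha=K^{-\kappa}$, where $c_0$ is a small absolute constant. If $\alpha>1/2$ there is nothing to prove. Suppose $\alpha\le1/2$ and $\|\mu*f\|_2>\alpha$, for a unit vector $f\ge0$ with $|\operatorname{supp}f|\le K^r$. We seek a contradiction.

Replace $\mu$ by $\check\mu*\mu$ conditioned on the set where $\langle gf,f\rangle\ge\alpha^3$. That set has mass at least $\alpha^3$. Now $\mu$ is symmetric, lines have mass at most $K^{-3/4}$, and
$$\langle gf,f\rangle\ge\alpha^3\quad\text{for all }g\in\operatorname{supp}\mu.\tag{6}$$

Put $J=\lceil\log_2(10r)\rceil$ and $1/\tau=\lfloor K^{1/(14J)}\rfloor$. Since $\log K\ge(\log2)/\kappa$, we have
$$\log(1/\tau)\asymp\frac{\log K}{\log r},\qquad r^{O(1)}\alpha^{-O(r\log r)}\le\tau^{-1/10}\tag{7}$$
for any fixed implied constants, once $r$ is large. We use (7) to absorb error terms.

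Call a probability measure $\sigma\le K^{1/2}\mu$ *regular* if, with $R=\operatorname{rad}(\operatorname{supp}\sigma)$, either $R\le r^{-2}$ or $\sigma$ is $(R/16,\tau)$-spread.

### 4.3. The case with no regular measure

Here the multipliers have many widely separated height scales, and each scale doubles the number of independent summands.

Let $T=2J+1$. By (6) and self-adjointness, $\|\mu^{*T}*f\|_2\ge\alpha^{3T}$. Lemma 4.2 gives $b_0\ne0$ such that $\psi(x)=\langle\mathsf t_{b_0x}f,f\rangle$ satisfies
$$\mathbb E\psi(a_1\cdots a_T)\ge\alpha^{25T}$$
for independent $\mu$-random multipliers $a_i$. The function $\psi$ is nonnegative and positive definite on $(L,+)$. Also $\psi(0)=1$ and $\sum\psi\le\|f\|_1^2\le K^r$.

For $j=0,\dots,2J$ in turn, apply Lemma 2.2 with $p_j=\tau^{3(2J-j)}$ to the factors not yet selected. Call the selected multiplier $W_j$ and its radius $R_j$. The total mass discarded is at most $T^2\tau$. So for some resulting product law,
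$$\mathbb E\psi(W_0\cdots W_{2J})\ge\alpha^{26T}.$$

After round $j$, each remaining law is at most $\tau^{-j-1}\mu$ and is $(R_j,p_j/\tau)$-spread. It gives mass at most $p_j/\tau^2$ to each set of radius at most $16R_j$. Otherwise conditioning on that set would give a regular measure, because $\tau^{-6J-1}\le K^{1/2}$. Consequently
$$\mathbb P(W_{j+1}\in A)\le\tau\quad\text{whenever }\operatorname{rad}A\le16R_j.\tag{8}$$
In particular $R_{j+1}>16R_j$.

The first selected law is at most $K^{1/2}\mu$. So $W_0$ has atoms of mass at most $K^{-1/4}$. That law is not regular, so $R_0>r^{-2}$ and hence $R_J\ge1$.

Fix suitable values of $W_1,\dots,W_J$, and rescale the other variables, absorbing the constants into $b_0$. We may then assume $h(W_j)\le R_j$ and
$$\mathbb E\psi(W_0W_{J+1}\cdots W_{2J})\ge\alpha^{26T}.$$
With primes denoting independent copies, define
$$Z_J=W_0-W_0',\qquad Z_j=W_jZ_{j-1}+W_j'Z_{j-1}'\quad(J<j\le2J).$$
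For every additive character $\chi$, induction and Jensen's inequality give
$$\mathbb E\chi(Z_j)\ge|\mathbb E\chi(W_0W_{J+1}\cdots W_j)|^{2^{j-J+1}}.$$
Since $\psi$ is an average of characters,
$$\mathbb E\psi(Z_{2J})\ge\alpha^{26T2^{J+1}}\ge\tau^{1/10}.$$

On the other hand, $h(Z_j)\le3R_j$ by induction. Suppose $(z,z')\mapsto W_jz+W_j'z'$ is not injective on pairs of possible values of $Z_{j-1}$. Then $W_j/W_j'$ is a ratio of two differences of such values, so its height is at most $14R_{j-1}$. By (8) this has probability at most $\tau$.

Condition on all copies of $W_{J+1},\dots,W_{2J}$. Outside an event of probability at most $2^J\tau$, the value of $Z_{2J}$ determines its $2^J$ independent copies of $Z_J$. Therefore
$$\mathbb E\psi(Z_{2J})\le2^J\tau+K^rK^{-2^J/4}<\tau^{1/10},$$
a contradiction.

### 4.4. The case with a regular measure

Let $\sigma$ be regular, of radius $R$, and put $\nu=\check\sigma*\sigma$. Lines have $\nu$-mass at most $K^{-1/4}$, and the multipliers of $\nu$ have height at most $2R$.

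**Step 1: a set with two kinds of moves.** By (6), $\langle\nu*f,f\rangle\ge\alpha^6$. Lemma 2.1(d) gives a set $X_0$ with $|X_0|\le K^r$ and minimum $\nu$-degree at least $\theta=\alpha^{15}$.

Apply Lemma 4.2 to its normalised indicator, and conjugate by a dilation so that $b_0=1$. Let $\beta$ be the law of $\mathsf t_{\pm a}$, with a random sign and $a$ a $\nu$-random multiplier. Then $\langle\beta*1_{X_0},1_{X_0}\rangle\ge\theta^9|X_0|$.

Successively delete points whose current $\beta$-degree is below $\theta^9/4$, or whose current $\nu*\nu$-degree is below $\gamma=\theta^{11}/10$. The set $E$ deleted for the second reason satisfies
$$\theta^2|E|^2/|X_0|\le\|\nu*1_E\|_2^2\le2\gamma|E|,$$
so $|E|\le\theta^9|X_0|/5$. If every point were deleted, we would have $\theta^9|X_0|\le2(\theta^9|X_0|/4+|E|)$, which is false.

So a nonempty set $X$ remains, with minimum $\nu*\nu$-degree at least $\gamma$. For each $x\in X$ there are at least $\theta^9K^{1/4}/4\ge K^{1/5}$ nonzero $b$ with $h(b)\le2R$ and $\mathsf t_bx\in X$.

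If $R\le r^{-2}$, Lemma 4.4 with height bound $2r^{-2}$ gives $|X|\ge K^{cr^2/\log r}>K^r$. Hence $R>r^{-2}$, and $\sigma$ is $(R/16,\tau)$-spread.

Apply Lemma 4.4 if $2R$ is small enough, and otherwise keep the given translations. We obtain $R'\ge\max(1,2R)$ and $Q\ge K^{1/5}$ with
$$\frac{R'}{\log Q}\ll\frac{R\log^2r}{\log K},\tag{9}$$
such that each $x\in X$ has $\mathsf t_bx\in X$ for at least $Q$ elements $b$ of $B=\{b\in L:h(b)\le R'\}$.

Let $t$ be the largest integer with $(\gamma/4)^t>2\sqrt\tau$. Then
$$t\asymp\frac1{\kappa\log r},\qquad s:=2t+1\le\sqrt Q,\tag{10}$$
where the second bound follows from $t\le\log K$.

**Step 2: a potential.** For $d,z\in L$ put $H_d(z)=\sum_vn_v\log\|(1,d,z)\|_v$, with Euclidean and sup norms as before. Comparing norms place by place gives
$$H_d\ge\max(H_0,h(d)),\qquad H_{da}\le H_d+h(a),\qquad H_d(z+db)\le H_d(z)+h(b)+1.\tag{11}$$
Similarly, $k_d=H_d-H_0$ satisfies $k_d(0)\le h(d)+1$, and $k_d(db)\le h(b)+1$ for $b\ne0$.

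The function $k_d$ is positive definite on $(L,+)$. Indeed its local terms, at finite and archimedean places respectively, are
$$\int_0^{\log^+|d|_v}1_{|z|_v\le e^y}\,dy\qquad\text{and}\qquad\frac12\int_1^{1+|d|_v^2}\frac{dy}{y+|z|_v^2}.$$
These are mixtures of indicators of subgroups and of Gaussians.

For finite nonempty $Y\subset L$, let $\Psi_d(Y)$ be the maximum of $\mathbb EH_d(Z-Z')$ over independent identically distributed $Z,Z'\in Y$. It is monotone in $Y$ and translation invariant. By (11),
$$\Psi_d(Y+dB)\le\Psi_d(Y)+4R'.\tag{12}$$

Call a set of at least $s$ points in one translate of $dB$ a *cluster*. We claim that if $d\neq0$, $h(d)\le2tR'$ and $Y$ is a union of clusters, then
$$\Psi_d(Y)\le\Psi_0(Y)+13R'.\tag{13}$$
Take a maximising law and replace each point by the uniform law on a cluster containing it. By (11), $\mathbb EH_d$ drops by at most $8R'$.

For the uniform law on a single cluster, $\mathbb Ek_d(Z-Z')\le4R'+(h(d)+1)/s\le5R'$. This expression is convex in the law, by positive definiteness. So the same bound holds for the mixture, which proves (13).

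**Step 3: growing a fibre.** After a right translation, assume $[1,0]\in X$. We maintain $w\in L^*$, a nonempty set $Y$ with $[w,Y]\subset X$, and a counter $m$. Writing $d=1/w$, we require
$$\Psi_0(Y)\le19mR',\qquad\Psi_d(Y)\le(19m+13)R'.\tag{14}$$
Start with $w=1$, $Y=\{0\}$ and $m=0$, and perform the following round $t$ times.

Call $g$ *admissible* if it maps at least $\gamma|Y|/2$ points of $[w,Y]$ into $X$. Admissible elements have $\nu*\nu$-mass at least $\gamma/2$. Apply one from $\operatorname{supp}(\nu*\nu)$, keep the images lying in $X$, and update $w,d,Y$. By (3), the new $Y$ lies in a translate of the old one. The multiplier has height at most $2R'$. So $h(d)\le2tR'$ throughout, and now
$$\Psi_0(Y)\le19mR',\qquad\Psi_d(Y)\le(19m+15)R'.$$
Let $Y^+$ be the union of the clusters in $Y$.

- If $|Y^+|\ge|Y|/2$, replace $Y$ by $Y^+$. Then (13) restores (14).
- Otherwise replace $Y$ by $\{z\in(Y\setminus Y^+)+dB:[w,z]\in X\}$, and increase $m$ by 1. Then (12) restores (14). Each point of $Y\setminus Y^+$ produces at least $Q$ points $z$, and each $z$ arises fewer than $s$ times. So the size is multiplied by at least $Q/(2s)\ge\sqrt Q/2$.

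At the end, $K^r\ge|Y|\ge(\gamma/4)^tQ^{m/2}\ge K^{-1}Q^{m/2}$. Also $Q\le K^r$, so $m+1\ll r\log K/\log Q$. By (9), (11) and (14), every admissible sequence ends with
$$h(w)\le19(m+1)R'\ll Rr\log^2r.$$

A sequence of $t$ independent $\nu*\nu$-random elements is admissible with probability at least $(\gamma/2)^t>2\sqrt\tau$. Their multipliers are $(R/16,\tau)$-spread. By Lemma 4.3, some admissible sequence ends with $h(w)>\sqrt tR/64$.

Hence $t\ll r^2\log^4r$. But (10) gives $t\gg c_0^{-1}r^2\log^4r$. For small $c_0$ this is a contradiction, and Proposition 4.1 follows. ∎

## 5. Proofs of Theorems 4, 1 and 3

*Proof of Theorem 4.* We may assume $F$ is algebraically closed, since a coset meets $\langle\operatorname{supp}\mu\rangle$ in a coset or not at all. We may also assume $K$ is large.

A measure on $\mathrm{PGL}_n$ lifts to $\mathrm{SL}_n$, and pulling back functions multiplies support sizes by at most $n$. So it suffices to treat $\mathrm{GL}_n$.

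Let $M=\infty$ in (a) and $M=K^r$ in (b). Let $\alpha<\Lambda(\mu,M)$. We must bound $\alpha$, and may assume $\alpha\ge2K^{-1/2}$. Let $\mu_0$ be $\mu$ conditioned on the set from Lemma 2.1(b).

Put $\epsilon=K^{-1/(2n^2)}$. Choose a subalgebra $\mathcal A$ of least dimension such that $\mu_0(g\mathcal A)\ge\epsilon^{n^2-\dim\mathcal A}$ for some invertible $g$. Condition on $g\mathcal A$ and translate to obtain a measure $\mu_1$ on $\mathcal A^\times$. Then:

- cosets of proper subalgebras of $\mathcal A$ have $\mu_1$-mass at most $\epsilon$;
- we have conditioned on a set of $\mu$-mass at least $1/(K\epsilon)$;
- every probability measure on $\operatorname{supp}\mu_1$ has $\Lambda(\cdot,M)\ge\alpha/2$.

Let $\mathcal J$ be the radical of $\mathcal A$, and write $\mathcal A/\mathcal J=\prod M_{N_i}(F)$.

**(a)** In characteristic zero some $N_i\ge2$, since otherwise $\mathcal A^\times$ is triangularisable. Push $\mu_1$ forward to $\mathrm{PGL}_{N_i}$ and lift to $\mathrm{SL}_{N_i}$. Proposition 3.1 gives $\alpha\le C\epsilon^c$.

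In characteristic $p$, first do the following. While some unused index with $N_i\ge2$ has a coset of a finite subgroup of $\mathrm{PGL}_{N_i}$ of current mass greater than $\epsilon^{1/n}$, condition on that coset and mark $i$ as used. There are at most $n/2$ such indices, so we retain $\mu_1$-mass at least $\epsilon^{1/2}$.

If no index with $N_i\ge2$ were left unused, a coset of a virtually soluble group would have $\mu$-mass greater than $1/K$. So one remains. Proposition 3.1 applies to it with $\epsilon^{1/n}$ in place of $\epsilon$.

**(b)** If some $N_i\ge2$, argue as in (a). Otherwise $\mathcal A=\bigoplus Fe_i\oplus\mathcal J$, with orthogonal idempotents $e_i$ summing to 1.

Suppose $e_i(\mathcal J/\mathcal J^2)e_j=0$ for all $i\ne j$. Then the spaces $e_i\mathcal Je_i$ generate $\mathcal J$, so the $e_i$ are central. Hence $\mathcal A^\times$ is the product of a central torus and $1+\mathcal J$. It is nilpotent of step at most $n-1$, contrary to hypothesis.

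So there are $i\ne j$ and a nonzero linear form $\varphi$ on $e_i(\mathcal J/\mathcal J^2)e_j$. Writing $x_i$ for the coefficient of $e_i$ in $x$, the map
$$x\mapsto\begin{pmatrix}x_i&\varphi(e_ixe_j)\\0&x_j\end{pmatrix}$$
is a homomorphism onto the upper triangular algebra. Modulo scalars it maps $\mathcal A^\times$ to $\mathrm{Aff}(F)$. Lines pull back to cosets of proper subalgebras, because a plane of $2\times2$ matrices containing 1 is an algebra. Proposition 4.1 now gives $\alpha/2\le2\epsilon^{c/\omega(2n^2r)}$. ∎

*Proof of Theorems 1 and 3.* We pass to tuples as in [JZ]. Let $\mu$ be uniform on $S$, and let $\widetilde X\subset X^k$ consist of the tuples with trivial stabiliser. By Jensen's inequality,
$$\Big(\frac{I(S,X)}{|S||X|}\Big)^k\le\frac{\mathbb E|X^k\cap gX^k|}{|X|^k}\le\phi_k(X)+\frac{\mathbb E|\widetilde X\cap g\widetilde X|}{|X|^k}.$$
Each orbit meeting $\widetilde X$ is a copy of $G$, so the last term is at most $\Lambda(\mu,|X|^k)$. Theorem 3 follows from Theorem 4(a).

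For Theorem 1, take $K=|S|^{\varepsilon_2}\ge|X|^\rho$. Then $|X|^k\le K^{k/\rho}$, and Theorem 4(b) bounds the last term by $C|X|^{-c\rho/\omega(k/\rho)}$. Take $k$-th roots. ∎

## 6. Proof of Theorem 2

By Martinet's towers and the lattice point counts in [BSSZ, §3], there is an absolute $C_0$ with the following property. There are totally real fields $L$ of arbitrarily large degree $d$ containing $K=2^d$ units $a$ and $K$ integers $b$ such that $|\log|a||\le C_0$ and $|b|\le C_0$ in every real embedding.

Let $S_0$ consist of the corresponding $K^2$ affine maps. A nilpotent subgroup of $\mathrm{Aff}(L)$ consists of translations or fixes a point. Its cosets therefore lie on lines, and each contains at most $K$ elements of $S_0$.

The group $\Gamma=\mathrm{Aff}(\mathcal O_L)$ is discrete in $\mathrm{Aff}(\mathbb R)^d$. By (3), $dw\,dy/|w|$ is left Haar measure on $\mathrm{Aff}(\mathbb R)$. For large $m$ define
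$$f_0([w,y])=\varphi\Big(\frac{\log|w|}m\Big)\varphi\Big(\frac y{me^m}\Big),\qquad\varphi(x)=\max(0,1-|x|).$$
A bounded dilation shifts the first argument by $O(1/m)$. A bounded translation shifts the second by $O(1/m)$ wherever the first factor is nonzero. Thus $\|gf_0-f_0\|_2\ll\|f_0\|_2/m$ for every embedding of every $g\in S_0$. For $f=f_0^{\otimes d}$ it follows that
$$\langle gf,f\rangle\ge e^{-Cd/m^2}\|f\|_2^2\qquad(g\in S_0).$$

Average over $S_0$ and integrate over a fundamental domain of $\Gamma$. The averaged inequality then holds for the restriction of $f$ to some orbit $\Gamma z$ on which $f\not\equiv0$.

Two points of $\Gamma z\cap\operatorname{supp}f$ differ by an element of $\Gamma$ whose coefficients have all conjugates bounded by $M=2me^{2m}$. There are at most $(2M+1)^d$ such algebraic integers, because distinct integers differ by at least 1 in some embedding.

Apply Lemma 2.1(d) to the symmetrisation of the uniform measure on $S_0$. We get $X_0\subset\Gamma$ with
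$$|X_0|\le K^{C_1m},\qquad I(S_0,X_0)\ge\tfrac15K^{-C_1/m^2}|S_0||X_0|,$$
where $C_1$ is absolute. Take $m=1/(4C_1\rho)$.

Embed $\Gamma$ in $\mathrm{GL}_2(\mathbb C)$. Let $Z$ be the cyclic group of scalar matrices of order $\lfloor K^{1/\varepsilon_2-2}/2\rfloor$, and put $S=S_0Z$. Then $K^{1/\varepsilon_2}/4\le|S|\le K^{1/\varepsilon_2}/2$. Cosets of nilpotent subgroups contain at most $|S|/K<|S|^{1-\varepsilon_2}$ elements of $S$, which is (H2).

For large $d$ we have $|X_0Z|\le|S|^r/4$. Let $X$ be a disjoint union of right translates of $X_0Z$ with $|S|^r/2\le|X|<|S|^r$. Then $|X|=K^{1/\rho+o(1)}$, and
$$I(S,X)\ge\tfrac15K^{-16C_1^3\rho^2}|S||X|\ge|S||X|^{1-C\rho^3}.\qquad∎$$
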